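# Uhlenbeck's theorem fails for the symmetric gradient

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all large $p$ and all sufficiently high dimensions, the symmetric $p$-Laplace system $\operatorname{div}(|\varepsilon u|^{p-2}\varepsilon u)=0$ has a weak solution with unbounded gradient. Thus Uhlenbeck's $C^{1,\alpha}$ theorem does not extend to the symmetric gradient. In dimension six we also construct singular solutions for generalized Newtonian fluids and for Hencky materials, with smooth, strictly monotone constitutive laws of any prescribed growth, including linear growth of the potential.

## 1. Introduction

Let $\varepsilon u=\frac12(\nabla u+\nabla u^{T})$ for $u:\mathbb R^n\to\mathbb R^n$, and let $|\cdot|$ be the Frobenius norm. Gmeineder [G] proved partial regularity for minimizers of convex functionals $\int f(\varepsilon u)$ of linear or $p$-growth. He singled out radial integrands as the case in which full regularity might be expected.

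For the full gradient this expectation is correct. Solutions of the $p$-Laplace system are $C^{1,\alpha}$ by Uhlenbeck's theorem [U], and [DSV, O] treat general radial integrands. For the symmetric gradient, the known results include:

- $C^{1,\alpha}$ regularity for $n=2$ [KMS, DKS], and for $p$ close to $2$ [BC];
- partial regularity [FS, G];
- $W^{1,2}$ regularity of $|\varepsilon u|^{(p-2)/2}\varepsilon u$ [BD], and $L^q$ estimates in a bounded range of exponents [DK].

Behn and Diening [BD] describe $C^{1,\alpha}$ regularity for the symmetric $p$-Laplacian as "completely open" for $n\ge3$. The question is also recorded as open, together with its Stokes counterpart, in [CGPS]. The classical singular minimizers [N, SY, MS] use non-radial integrands built to fit a given map, so they do not decide it.

We answer the question negatively for the model equation itself.

**Theorem 1.** There are constants $p_0>2$ and $0<b_0<b_1$ with the following property. For every $p\ge p_0$ there is $n_0(p)$ such that, for every $n\ge n_0(p)$, the system
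$$\operatorname{div}\big(|\varepsilon u|^{p-2}\varepsilon u\big)=0\quad\text{in }\mathbb R^n$$
has a weak solution $u\in W^{1,p}_{\rm loc}(\mathbb R^n;\mathbb R^n)$ that is positively homogeneous of degree $\alpha\in(0,1)$, where
$$b_0\le(p-1)(1-\alpha)\le b_1 .$$
Away from the origin, $u$ is smooth and $\varepsilon u\neq0$. In particular, $|\varepsilon u|\to\infty$ at the origin.

By convexity, $u$ is a local minimizer of $\int|\varepsilon u|^p$. Since $\nabla u\notin L^q_{\rm loc}$ for $q\ge n/(1-\alpha)$, Calderón–Zygmund estimates fail for large exponents.

Moreover, $|\varepsilon u|$ is bounded below on the unit ball, so we may modify the integrand near $0$. Hence the singular set in the $p$-growth theorem of [G] can be nonempty for a smooth radial integrand whose Hessian is everywhere positive definite.

If the constitutive law may be altered on an arbitrarily short interval, six dimensions suffice. Call $g\in C^1[0,\infty)\cap C^\infty(0,\infty)$ *admissible* if $g',g''>0$ on $(0,\infty)$. Write $\varepsilon^Du$ for the trace-free part of $\varepsilon u$.

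**Theorem 2.** Let $g_0$ be admissible and let $\mathcal I\subset(0,\infty)$ be a nonempty open interval.

**(a)** There is an admissible $g$, with $g'=g_0'$ outside $\mathcal I$, such that for every $n\ge6$ the system
$$\operatorname{div}\Big(g'(|\varepsilon u|)\frac{\varepsilon u}{|\varepsilon u|}\Big)=\nabla\pi,\qquad \operatorname{div}u=0$$
has a Lipschitz weak solution on $\mathbb R^n$ with $|\varepsilon u|$ discontinuous at the origin.

**(b)** For every sufficiently large $K$ there is an admissible $g$, with $g'=g_0'$ outside $\mathcal I$, such that
$$\int g(|\varepsilon^Du|)+\tfrac K2(\operatorname{div}u)^2$$
has a local minimizer on $\mathbb R^6$ for which $|\varepsilon^Du|$ is discontinuous and $\operatorname{div}u$ is unbounded at the origin.

One may take $g_0=t^2/2$, which gives smooth uniformly convex problems. One may also take $g_0=t^p/p$ for any $p>1$, or $g_0=\sqrt{1+t^2}$.

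The constants $p_0$ and $n_0(p)$ are not explicit. We do not settle dimension three, nor the Stokes system with an exact power law.

**Method.** For Theorem 1 we use $O(3)\times O(m)$ symmetry and shoot in two parameters, one of which is the degree of homogeneity. We let $m\to\infty$ and then $p\to\infty$. In the limit, the stress can vanish on a cone, across which one principal strain changes sign. This produces a nontrivial profile, and the regularity condition at the far axis then selects a degree below one. The Poincaré–Miranda theorem transfers the construction to finite $p$ and $m$. Theorem 2 is proved independently in Section 5.

## 2. Reduction to an ODE

### 2.1. The ansatz

Write $(x,z)\in\mathbb R^3\times\mathbb R^m$ and set
$$h=\frac1m,\qquad \sigma=\sqrt h\,|z|,\qquad \rho=\frac{|x|}{\sigma},\qquad \gamma=\frac{\beta}{p-1},\qquad\alpha=1+\gamma ,$$
where $\beta<0$ is a parameter. We seek
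$$u(x,z)=\sigma^\gamma\big(e(\rho)\,x,\ h\,\zeta(\rho)\,z\big).\tag{2.1}$$
In Sections 2–4, a prime denotes $d/d\rho$ and a dot denotes $\rho\,d/d\rho$. Define $D,E,X,G$ by
$$\dot e=D,\qquad \dot\zeta=2\rho X+\rho^2(D-\gamma e),\qquad E=e+D,\qquad G=\alpha\zeta-\dot\zeta.\tag{2.2}$$

On the plane spanned by $(x/|x|,0)$ and $(0,z/|z|)$, the matrix $\sigma^{-\gamma}\varepsilon u$ equals
$$\begin{pmatrix}E&\sqrt h X\\ \sqrt hX&hG\end{pmatrix}.$$
On the orthogonal complement it has the eigenvalue $e$ twice and the eigenvalue $h\zeta$ with multiplicity $m-1$. Put
$$t^2=E^2+2e^2+2hX^2+h^2G^2+h(1-h)\zeta^2,\qquad a=(t^2/3)^{(p-2)/2},\qquad B=\dot a/a .$$

A tensor field of this shape, with block entries $\Sigma_{ij}$ and remaining eigenvalues $\Sigma_x,\Sigma_z$, is divergence free if and only if
$$\partial_{|x|}\Sigma_{11}+\partial_{|z|}\Sigma_{12}+\frac{2(\Sigma_{11}-\Sigma_x)}{|x|}+\frac{(m-1)\Sigma_{12}}{|z|}=0,$$
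$$\partial_{|x|}\Sigma_{12}+\partial_{|z|}\Sigma_{22}+\frac{2\Sigma_{12}}{|x|}+\frac{(m-1)(\Sigma_{22}-\Sigma_z)}{|z|}=0 .$$
The components of the stress have the form $\sigma^\beta f(\rho)$. At $\sigma=1$, their derivatives in $|x|$ and $|z|$ are $\dot f/\rho$ and $\sqrt h(\beta f-\dot f)$. The system therefore becomes
$$\begin{aligned}
\dot D+3D+BE+(1-h)\rho X+h\rho\big[(\beta-B)X-\dot X\big]&=0,\\
\dot X+(2+B)X+(1-h)\rho(G-\zeta)+h\rho\big[(\beta-B)G-\dot G\big]&=0.
\end{aligned}\tag{2.3}$$

We treat $h\ge0$ as a real parameter. By (2.2), the equations (2.3) are linear in $(\dot D,\dot X)$. At $h=0$ their coefficient matrix is triangular, with diagonal entries $1+(p-2)E^2/t^2$ and $1$. Hence, for fixed $p>2$ and small $h$, they define a smooth first-order system for $(e,\zeta,D,X)$ near any given compact set on which $t>0$.

### 2.2. The end $\rho=0$

We use the following standard fact. Suppose that
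$$\dot v=A(v-v_0)+\mathcal N(\rho,v),$$
where $A$ is diagonalizable with nonpositive eigenvalues, and $\mathcal N$ is smooth with $\mathcal N=O(\rho+|v-v_0|^2)$. Then there is a unique local solution with $v-v_0=O(\rho)$, and it depends continuously on parameters. Indeed, the equation
$$v(\rho)-v_0=\int_0^\rho(\rho/r)^A\,\mathcal N(r,v(r))\,\frac{dr}r$$
is solved on a short interval by contraction in the norm $\sup|v-v_0|/\rho$.

At $\rho=0$, the states with $D=X=0$ and $e\ne0$ are equilibria of (2.2)–(2.3). The linearization there is $(e,\zeta,D,X)\mapsto(D,0,-3D,-2X)$. We may therefore consider the solution with
$$e(0)=-1,\qquad \zeta(0)=c/\gamma,\qquad D(0)=X(0)=0 .\tag{2.4}$$
Our shooting parameters are $c>0$ and $\beta<0$.

### 2.3. The end $\rho=\infty$

Where $e>0$, define
$$\delta=\frac De,\quad y=\frac\zeta e,\quad Q=\gamma y,\quad Y=\frac{\rho X}e,\quad H=\rho^2(\delta-\gamma),\quad W=2Y+H-Q .\tag{2.5}$$
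By (2.2), $W=(\zeta-G)/e$. Put $Y_*=-\alpha\beta-2\gamma$.

**Lemma 3.** Fix $p>2$, $y_*>0$, and a compact interval of values of $\beta$ on which $\alpha>0$. There are $C_*$ and $L_*$ with the following property. For $L\ge L_*$ and $0<h\le L^{-2}$ there is a continuous $\mathbb R^2$-valued function $\Phi(y,\beta)$, defined for $|y|\le y_*$, with $|\Phi|\le C_*L^{-2}$, such that any state at $\rho=L$ satisfying
$$e>0,\qquad |y|\le y_*,\qquad (Y-Y_*,W)=\Phi(y,\beta)\tag{2.6}$$
continues to a solution on $[L,\infty)$. Along this solution $e>0$, $y$ converges, and $(Y-Y_*,W)=O(\rho^{-2})$.

*Proof.* Let $s=\rho^{-2}$, $\nu=s+h$ and $f=(Y-Y_*,W)$. We use $(y,f)$ as unknowns. Then
$$H=W-2Y+\gamma y,\qquad\delta=\gamma+sH,\qquad \dot y=W-sHy .$$
Set
$$T=t^2/e^2=(1+\delta)^2+2+2hsY^2+h^2(y-W)^2+h(1-h)y^2 .$$
We have $B=(p-2)(\delta+\dot T/2T)$, and
$$\Gamma:=\beta-B-\delta=-(p-1)sH-(p-2)\dot T/2T.$$
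Equations (2.3) become
$$\begin{aligned}
\dot\delta+\delta(3+\delta)+B(1+\delta)+Y+h(\Gamma Y-\dot Y)&=0,\\
s\big(\dot Y+(1+\delta+B)Y\big)-W+h\big(\dot W+\Gamma(y-W)+sHy\big)&=0,
\end{aligned}\tag{2.7}$$
where $\dot\delta=s(\dot W-2\dot Y+\gamma\dot y-2H)$.

The terms of $\dot T/2$ that contain $\dot f$ are $\alpha s(\dot W-2\dot Y)+O(\nu^2)\dot f$. The terms of (2.7) that do not contain $\dot f$ reduce to $(Y-Y_*,-W)$ both when $s=h=0$ and when $s=W=0$. Consequently,
$$\big(h\,\mathrm{Id}+s\mathsf M+O(\nu^2)\big)\dot f=f+s\,r_1+hW\,r_2,$$
where
$$\mathsf M=\begin{pmatrix}2\Lambda&-\Lambda\\1&0\end{pmatrix},\qquad \Lambda=1+\frac{(p-2)\alpha^2}{\alpha^2+2}>1,$$
and $r_1,r_2$ and the $O(\nu^2)$ term are smooth in $(s,h,y,f,\beta)$.

The eigenvalues $m_{1,2}=\Lambda\pm\sqrt{\Lambda^2-\Lambda}$ of $\mathsf M$ are positive and distinct. In an eigenbasis we obtain, for small $\nu$,
$$\dot f_i=\frac{f_i+\mathcal R_i}{h+m_is},\qquad \mathcal R=s\,\tilde r_1+\nu\,\tilde r_2 f .$$
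Here $\tilde r_1,\tilde r_2$ and their first derivatives in $(y,f)$ are bounded for $|y|\le y_*+1$ and $|f|\le1$, uniformly in small $s,h>0$.

Let $\tau=\log\rho$ and $k_i=(h+m_is)^{-1}$. Given $|y_0|\le y_*$, consider the map $(y,f)\mapsto(\hat y,\hat f)$ defined by
$$\hat y(\tau)=y_0+\int_{\log L}^\tau(W-sHy),\qquad
\hat f_i(\tau)=-\int_\tau^\infty k_i(\tau')\exp\Big(-\int_\tau^{\tau'}k_i\Big)\mathcal R_i(\tau')\,d\tau' .$$
The last kernel has mass one, and $s$ is decreasing. Put $\|f\|=\sup|f|/s$ and $\nu_0=2L^{-2}$. For a fixed large $C_*$ and all large $L$, the map preserves the set of continuous functions with $|y-y_0|\le1$ and $\|f\|\le C_*$. On this set, differences satisfy
$$\|\Delta\hat f\|\le C\big(\|\Delta y\|_\infty+\nu_0\|\Delta f\|\big),\qquad
\|\Delta\hat y\|_\infty\le C\nu_0\big(\|\Delta y\|_\infty+\|\Delta f\|\big).$$
So the map is a contraction for the norm $\|y\|_\infty+\sqrt{\nu_0}\|f\|$. Its fixed point depends continuously on $(y_0,\beta)$. Let $\Phi(y_0,\beta)$ be the value of $f$ at $\rho=L$, and recover $e$ from $\dot e=\delta e$. ∎

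**Lemma 4.** Suppose that the solution (2.4) exists on $[0,L]$ with $t>0$ and satisfies (2.6), where $h=1/m$ and $n=m+3>2|\beta|+2$. Then its continuation defines, by (2.1), an $\alpha$-homogeneous weak solution in $W^{1,p}_{\rm loc}(\mathbb R^n;\mathbb R^n)$. Away from the origin it is smooth and $\varepsilon u\ne0$.

*Proof.* In the adapted frame, the nonzero entries of $\sigma^{-\gamma}\nabla u$ are
$$E,\quad e,\quad hG,\quad h\zeta,\quad -\sqrt h\,\rho(D-\gamma e),\quad \sqrt h\,\zeta'.$$
As $\rho\to0$, the last two entries and $E-e$ tend to zero.

As $\rho\to\infty$, the function $\rho^{-\gamma}e$ has a positive limit, since $\delta-\gamma=O(\rho^{-2})$. The ratios $E/e$ and $\zeta/e$ converge. The ratios
$$\frac{\zeta-G}e=W,\qquad \frac{\rho(D-\gamma e)}e=\frac H\rho,\qquad \frac{\zeta'}e=\frac{2Y+H}\rho$$
tend to zero. Thus $u\in C^1(\mathbb R^n\setminus\{0\})$, and $\varepsilon u\neq0$ there.

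The equation holds off the subspaces $\{x=0\}$ and $\{z=0\}$. These have codimension at least two, and the stress is locally bounded away from the origin. A cutoff argument therefore gives the equation in $\mathbb R^n\setminus\{0\}$. The stress is $\beta$-homogeneous and $n-1+\beta>0$, so a second cutoff removes the origin. Also $p\gamma>-n$, so $u\in W^{1,p}_{\rm loc}$.

Away from the origin, the linearized system has continuous coefficients and satisfies the Legendre–Hadamard condition. Smoothness follows from difference quotients and linear elliptic theory. ∎

## 3. The limit $h=0$, $p\to\infty$

Set $h=0$ and $q=\gamma\zeta$, so that $t^2=E^2+2e^2$, $q(0)=c$ and $Q=q/e$. We have $t\dot t=E(\dot D+3D)-2D^2$. With
$$\mu=\frac{t^2}{t^2+(p-2)E^2},$$
the system reads
$$\begin{aligned}
\dot e&=D, & \dot D&=-3D-\mu\rho X+2(1-\mu)D^2/E,\\
\dot q&=\gamma\big(2\rho X+\rho^2(D-\gamma e)\big), & \dot X&=(2\rho^2-2-B)X+\rho\big(\rho^2(D-\gamma e)-q\big),
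\end{aligned}\tag{3.1}$$
where
$$B=-(1-\mu)\frac{\rho X+2D^2/E}{E}.$$
Where $E\neq0$, this system is smooth in $1/p$ up to $1/p=0$, at which point $\mu=\gamma=0$.

To cross $E=0$ we use the stresses $Z=aE$ and $J=aX$. They satisfy
$$Z'=-\frac{2aD}\rho-J,\qquad J'=\Big(2\rho-\frac2\rho\Big)J+a\big(\rho^2(D-\gamma e)-q\big).\tag{3.2}$$

### 3.1. The limit profile

We define a profile in two phases. Lemma 6 will show that it is the limit of the solutions (2.4).

**Phase I.** Let $e=E=-1$, $q=c$, $Z=-a$ and $J=a'$, where $a$ is the regular solution of
$$\big(\rho^2\exp(-\rho^2)\,a'\big)'=-c\,\rho^2\exp(-\rho^2)\,a,\qquad a(0)=1.$$
While $a>0$, the function $\rho^2\exp(-\rho^2)a'$ is negative and decreasing. So $a$ has a first zero $\rho_1=\rho_1(c)$, and $J_1:=a'(\rho_1)<0$. Both depend continuously on $c>0$.

As $c\to0$, we have $a\to1$ locally uniformly, so $\rho_1\to\infty$. As $c\to\infty$, we have $a(r/\sqrt c)\to\sin r/r$, so $\rho_1\to0$.

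**Phase II.** For $\rho>\rho_1$, let
$$E=\sqrt{3-2e^2},\qquad \dot e=D=E-e,\qquad e(\rho_1)=-1 .$$
Then $e$ is a fixed increasing function of $\rho/\rho_1$ with limit $1$. Linearizing at $e=1$ gives
$$0<D\le C(\rho_1/\rho)^3.\tag{3.3}$$
Let $q$ be the constant
$$q_+=c-2I\beta,\qquad\text{where}\quad I=\int_{-1}^1\frac{r^2}{r^2+2}\,dr\in\big(0,\tfrac13\big).\tag{3.4}$$
Finally, let $(Z,J)$ solve the linear system (3.2) with $a=Z/E$, $\gamma=0$ and $(Z,J)(\rho_1)=(0,J_1)$. At any zero of $Z$ we have $Z'=-J\neq0$. In particular, $Z>0$ just to the right of $\rho_1$.

In both phases, as long as $a>0$, the quantities $(e,D,X=J/a,q)$ solve (3.1) with $\mu=\gamma=0$.

**Lemma 5.** There are $0<c_0<c_1$, with $c_1\ge2$, such that for all $\beta\in[-c_1,0]$:

1. if $c=c_1$, then $Z>0>J$ on $(\rho_1,\infty)$;
2. if $c=c_0$, then $Z$ has a zero in $(\rho_1,\rho_1+1)$.

*Proof.* (1) By (3.3), for large $c=c_1$ we have $\rho^2D\le C\rho_1^2<c\le q_+$. Thus $J'<0$ whenever $J=0<Z$, and $Z'>0$ whenever $Z=0>J$. The nonzero solution $(Z,J)$ therefore cannot leave the quadrant $Z>0>J$.

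(2) Let $c\to0$. Then $\rho_1\to\infty$, while $q_+$ stays bounded. Put $\rho=\rho_1+r/\rho_1$, $\hat Z=\rho_1Z/|J_1|$ and $\hat J=J/|J_1|$. On bounded $r$-intervals, $E\to1$ and $D\to2$. So (3.2) converges, uniformly in $\beta$, to
$$\hat Z_r=-\hat J,\qquad \hat J_r=2\hat J+2\hat Z,\qquad (\hat Z,\hat J)(0)=(0,-1).$$
The solution has $\hat Z=\exp(r)\sin r$, which changes sign at $r=\pi$. ∎

### 3.2. The shooting rectangle

Fix
$$\mathcal P=[c_0,c_1]\times[-c_1,-c_0/2],\qquad \omega=\frac{Ic_0}2,\qquad \eta=\frac{\min(\omega,1)}8 .$$
Since $q_++2\beta=c+2(1-I)\beta$,
$$q_++2\beta\ge2\omega\ \text{ on }\{\beta=-c_0/2\},\qquad q_++2\beta\le-2\omega\ \text{ on }\{\beta=-c_1\}.\tag{3.5}$$

Let $R>1+\max_{[c_0,c_1]}\rho_1$; it will be fixed in Section 4. Write $H_\infty,Q_\infty,W_\infty$ for the quantities (2.5) of the limit profile at $\rho=R$, with $\gamma=0$ and $Q=q/e$. By (3.3), for large $R$ we have throughout $\mathcal P$
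$$e(R)>0,\qquad |H_\infty|<\eta/2,\qquad |Q_\infty-q_+|<\eta/2.\tag{3.6}$$
Define
$$\mathcal S=\{(c,\beta)\in\mathcal P:\ Z>0\text{ on }(\rho_1,R],\ \ W_\infty\le1\}.$$

This set is compact. Indeed, at a limit point we have $Z\ge0$ on $(\rho_1,R]$. Zeros of $Z$ are simple, so the only possible zero there is $R$, and then $J(R)>0$. That would force $W_\infty\to+\infty$ along the approximating sequence.

The condition $Z>0$ on $(\rho_1,R]$ is open in the parameters. Together with Lemma 5 and (3.6), this gives:

- **(S1)** $W_\infty=1$ on the boundary of $\mathcal S$ relative to $\mathcal P$.
- **(S2)** The side $\{c=c_0\}$ is disjoint from $\mathcal S$.
- **(S3)** The side $\{c=c_1\}$ lies in $\mathcal S$, and $W_\infty<-1$ on it.

**Lemma 6.** Let $h=0$. For large $p$ and all $(c,\beta)\in\mathcal S$, the solution (2.4) exists on $[0,R]$ with $t>0$. As $p\to\infty$, its state $(e,D,X,q)$ at $R$ converges to that of the limit profile, uniformly on $\mathcal S$.

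*Proof.* It suffices to consider a sequence $p\to\infty$ together with parameters converging in $\mathcal S$. By §2.2 and continuous dependence in (3.1), the solutions converge to Phase I locally uniformly on $[0,\rho_1)$. So does $a$, since $\dot a=Ba$ and $a(0)=1$.

*Bounds near $\rho_1$.* Suppose that $|e+1|\le\frac1{10}$ and $|Z|\le1$. Then $|E|\le2$, since otherwise $a\ge1$ and $|Z|>2$. If $|E|\le\frac12$, then $t^2\le2.67$, and so $a\to0$ uniformly. Hence
$$|E|\le2,\qquad a\le2|Z|+o(1).\tag{3.7}$$

The function $X$ is not uniformly bounded near $\rho_1$, so $q$ needs separate treatment. The first equation of (3.2) gives
$$X=-E'-\frac{2D}\rho-(p-2)\frac{E(EE'+2ee')}{t^2}.$$
Define
$$\Theta(e,E)=\int_0^E\frac{r^2\,dr}{r^2+2e^2},\qquad \tilde q=q+2\gamma E+2\gamma(p-2)\Theta(e,E).$$
The terms containing $E'$ cancel, and
$$\tilde q\,'=\gamma\rho(D-\gamma e)-\frac{4\gamma D}\rho+2\gamma(p-2)\Big(\Theta_e-\frac{2eE}{t^2}\Big)\frac D\rho .$$
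Since $\gamma(p-2)\to\beta$, both $\tilde q\,'$ and $\tilde q-q$ are bounded uniformly in $p$.

Start at $\rho_1-\vartheta$, with $\vartheta>0$ small and fixed. As long as $\rho\le\rho_1+\vartheta$, $|e+1|\le\frac1{10}$, $|Z|\le1$ and $|J-J_1|\le1$, the function $q$ stays bounded. By (3.2) and (3.7), the functions $e,Z,J,\tilde q$ are then Lipschitz with a constant independent of $p$ and $\vartheta$.

For small $\vartheta$ and large $p$, these constraints therefore persist up to $\rho_1+\vartheta$. On this interval $Z=O(\vartheta)$, $J=J_1+O(\vartheta)$ and $Z'\ge|J_1|/2$. For each fixed $p$, the function $a$ has a positive lower bound there. Thus $X=J/a$ stays finite, and the solution exists on the whole interval.

*Identification of the limit.* Pass to a subsequence along which $e,Z,J,\tilde q$ converge uniformly on $[\rho_1-\vartheta,\rho_1+\vartheta]$. The limit has $(e,Z,J)=(-1,0,J_1)$ at $\rho_1$, and $Z>0$ to the right of $\rho_1$.

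On compact subsets of $(\rho_1,\rho_1+\vartheta]$, (3.7) and $a\ge Z/2$ bound $a$ above and below by positive constants. On these sets, therefore,
$$t^2\to3,\qquad E\to\sqrt{3-2e^2},\qquad q'\to0.$$
The limit of $\tilde q$ is continuous at $\rho_1$. Hence the constant limit of $q$ on the right equals
$$c+2\beta\,\Theta(-1,-1)-2\beta\,\Theta(-1,1)=q_+ .$$
So the limit is Phase II, and the whole sequence converges. On $[\rho_1+\vartheta,R]$ the limit has $a>0$ and $E\ge1$. Continuous dependence in (3.1) completes the proof. ∎

## 4. Proof of Theorem 1

We fix the remaining constants in the order $R$, $p$, $L$, $h$. In Steps 1–3 we take $h=0$.

Let $M=2c_1+2$ and $N=8M$. For parameters in $\mathcal S$, define
$$\Omega=Q(R)+2\beta,\qquad V(\rho)=H(\rho)-\Omega .$$
By (3.6) and Lemma 6, for large $p$,
$$|H(R)|<\eta,\qquad|Q(R)-q_+|<\eta,\qquad |Q(R)|,\ |\Omega|\le M-1 .\tag{4.1}$$

### Step 1. Equations for $\rho\ge R$

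Consider the region
$$\rho\ge R,\qquad|W|\le\eta,\qquad|V|\le N,\qquad|Q|\le M.$$
Put
$$\lambda=\frac{3\rho^2}{p-1},\qquad \iota=\frac1{R^2}+\frac1p.$$
All $O$-constants in this step depend only on $c_1$. In the region, $H$, $Y$ and $B$ are bounded, and
$$\delta=\gamma+H/\rho^2=O(\iota),\qquad \mu\rho^2=\lambda(1+O(\iota)).$$
From (3.1) we get $\dot\delta=-3\delta-\mu Y+O(\delta^2)$, and
$$\begin{aligned}
\dot Y&=\rho^2W-(1+\delta+B)Y,\\
\dot Q&=\gamma W-HQ/\rho^2,\\
\dot H&=-H-\lambda(Y+\beta)+O\big(\iota(1+\lambda)\big).
\end{aligned}$$

The first two equations give $(Q-\gamma Y/\rho^2)^{\displaystyle\cdot}=O(\rho^{-2})$. Hence $Q=Q(R)+O(R^{-2})$, and the bound $|Q|=M$ is never reached if $R$ is large. By the definition of $W$,
$$2(Y+\beta)=W-V+O(\iota).$$
Also $Y_*=-\beta+O(1/p)$.

We now fix $R$ large, and then $p_0$ large. For $p\ge p_0$ we then have, in the region,
$$|\dot W-2\rho^2W|\le\eta\rho^2,\tag{4.2}$$
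$$\Big|\dot V-\Big(\frac\lambda2-1\Big)V+\Omega\Big|\le\eta(1+\lambda),\tag{4.3}$$
$$|V-W+2(Y-Y_*)|\le\eta/4.\tag{4.4}$$
We take $p_0$ so large that also $\alpha>\frac12$ on $\mathcal P$. By Lemma 6, (S1) and (S3), we may further assume that $W(R)>\eta$ on the relative boundary of $\mathcal S$, and that $W(R)<-\eta$ on $\{c=c_1\}$. Fix $p\ge p_0$.

### Step 2. Exits and signs

*Every exit from the region is transversal.* At $|W|=\eta$ this follows from (4.2).

If $|V|\ge M$, then (4.3) gives $|V|^{\displaystyle\cdot}\le\lambda|V|$. Since $|V(R)|<M$ and $\dot\lambda=2\lambda$, we get $|V|\le M\exp(\lambda/2)<N$ as long as $\lambda\le4$. If $\lambda\ge4$ and $|V|=N$, then
$$|V|^{\displaystyle\cdot}\ge\lambda N/4-M-\lambda>0 .$$

*The sign of $V$ is fixed on the two $\beta$-sides of $\mathcal P$.* Suppose that $\beta=-c_0/2$. By (3.5) and (4.1), $\Omega\ge\omega$ and $V(R)<-\Omega/2$. At a point where $V=-\Omega/2$, (4.3) gives
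$$\dot V\le-\Omega/2-\lambda\Omega/4+\eta(1+\lambda)<0 .$$
So $V\le-\omega/2$ as long as the solution stays in the region. In the same way, $V\ge\omega/2$ when $\beta=-c_1$.

### Step 3. The shooting map

Apply Lemma 3 with $\beta\in[-c_1,-c_0/2]$ and $y_*=2M(p-1)/c_0+1$. Fix $L>\max(R,L_*)$ with $3C_*L^{-2}\le\eta/8$.

For parameters in $\mathcal S$, stop the solution at the first $\rho\in[R,L]$ at which $|W|\ge\eta$ or $|V|\ge N$. If there is no such point, stop at $L$. By transversality, the stopping point depends continuously on the parameters. Let $F=(F_1,F_2)$ be the value of $(W,V)$ there, with $F_1$ truncated to $[-\eta,\eta]$.

We extend $F$ to $\mathcal P$. By (4.1) and Tietze's theorem, the function $V(R)$ on $\mathcal S$ has a continuous extension $\tilde V$ to $\mathcal P$ with
$$|\tilde V+q_++2\beta|\le2\eta.$$
Set $F=(\eta,\tilde V)$ outside $\mathcal S$. On the relative boundary of $\mathcal S$ the solution stops at $R$ with $W>\eta$, so $F$ is continuous on $\mathcal P$.

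By (S2), (3.5) and Steps 1 and 2,
$$\begin{aligned}
F_1&=\eta\ \text{ on }\{c=c_0\}, & F_1&=-\eta\ \text{ on }\{c=c_1\},\\
F_2&\ge\omega/2\ \text{ on }\{\beta=-c_1\},\quad & F_2&\le-\omega/2\ \text{ on }\{\beta=-c_0/2\}.
\end{aligned}\tag{4.5}$$
Let $\mathcal K\subset\mathcal S$ be the compact set of parameters whose stopping point is $L$. Outside $\mathcal K$, either $|F_1|=\eta$ or $|F_2|=N$.

### Step 4. Finite dimension

For parameters in $\mathcal K$, the solutions with $h=0$ exist on $[0,L]$ with $t>0$. They satisfy $e(L)>0$ and $|y(L)|=|Q(L)/\gamma|\le y_*-1$.

By §§2.1–2.2, for all small $h>0$ the solutions (2.4) also exist on $[0,L]$ with $t>0$. As $h\to0$ they converge to the solutions with $h=0$, uniformly over $\mathcal K$. For these solutions define, at $\rho=L$,
$$(d_1,d_2)=(Y-Y_*,W)-\Phi(y,\beta),\qquad \Psi=(d_2,\ d_2-2d_1).$$
The map $\Psi$ is continuous on $\mathcal K$. By (4.4) and the choice of $L$, for all small $h$,
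$$|\Psi_i-F_i|\le\eta/2\quad\text{on }\mathcal K,\qquad i=1,2.$$

Extend $\Psi-F$ to a continuous map $\Xi$ on $\mathcal P$ with the same bounds. By (4.5), each component of $F+\Xi$ has opposite signs on the corresponding pair of opposite sides of $\mathcal P$. By the Poincaré–Miranda theorem, $F+\Xi$ has a zero.

At this zero $|F_1|,|F_2|\le\eta/2$, so the zero lies in $\mathcal K$. There $\Psi=0$, which is condition (2.6). Lemma 4 now gives the required solution for every sufficiently large $m$. Since $(p-1)(1-\alpha)=-\beta$, Theorem 1 holds with $b_0=c_0/2$ and $b_1=c_1$. ∎

## 5. Proof of Theorem 2

The notation of this section is independent of Sections 2–4. We perturb a linear flow and a constant viscosity so that the magnitudes of strain and stress increase together. We then read off $g$. Fitting the integrand to the map is in the tradition of [N, SY, MS], but here only a function of one variable is available.

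Write $\mathbf x=(x,z)\in\mathbb R^3\times\mathbb R^3$ and set
$$r=|\mathbf x|,\qquad \mathsf N\mathbf x=(-x,z),\qquad \xi=\frac{\mathbf x\cdot\mathsf N\mathbf x}{r^2},\qquad w=1-\xi^2 .$$
By Whitney's theorem on even functions, smooth $O(3)\times O(3)$-invariant functions on $S^5$ are smooth functions of $\xi\in[-1,1]$. Primes now denote $d/d\xi$. We have
$$|\nabla_S\xi|^2=4w,\qquad \Delta_Sf=4wf''-12\xi f',\qquad \sup|f'|\le C\|f\|_{C^2(S^5)} .\tag{5.1}$$
The last bound holds because $\nabla_Sf$ vanishes on $\{w=0\}$, and $|\nabla_S\xi|$ is comparable to the distance from that set.

### 5.1. The first-order perturbation

Given a smooth function $j$ on $[0,1]$, let $Q$ be the odd function with $Q'(\xi)=j(w)$. Define $\varphi_1$, $\tau$ and the odd function $a_1$ by
$$\varphi_1=\xi Q-\tfrac13wQ',\qquad \tau=Q-\tfrac19w(wQ')',\qquad (\Delta_S+12)\varphi_1+4wa_1'=-20j(0).\tag{5.2}$$

**Lemma 7.** The function $a_1$ is smooth on $[-1,1]$. If
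$$j(w)=(w+\epsilon)^{1/4}\big(w+\tfrac1{10}\big)^{-3/2}$$
with $\epsilon>0$ small, then $\tau'>0$ and $\tau'+a_1'>0$ on $[-1,1]$.

*Proof.* Let $A=2w\frac d{dw}+2$. Differentiating (5.2) gives
$$\begin{aligned}
9\tau'&=(9-A^2)j+wA(A+1)j,\\
3wa_1'&=(A+1)(A+3)j-15j(0)-w(A+2)(A+3)j .
\end{aligned}\tag{5.3}$$
The last right-hand side vanishes at $w=0$, so $a_1$ is smooth.

*Small $w$.* Put $k=w/(w+\epsilon)\in[0,1)$. Uniformly in $\epsilon$,
$$\frac{Aj}j=2+\frac k2+O(w),\qquad \frac{A^2j}j=\Big(2+\frac k2\Big)^2+k(1-k)+O(w),\qquad \frac{j(0)}{j}\le1+Cw .$$
By (5.3),
$$\frac{9\tau'}j\ge\frac52-Cw,\qquad \frac{3a_1'}j\ge\frac4{w+\epsilon}-C.$$
So there is $w_0>0$ such that $\tau'>0$ and $a_1'>0$ whenever $w\le w_0$ and $\epsilon\le w_0$.

*The range $w_0\le w\le1$.* As $\epsilon\to0$, the expressions (5.3) converge uniformly in this range. It therefore suffices to prove strict positivity for $\epsilon=0$. Put $v=1/(1+10w)\in(0,1)$. Then
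$$\ell:=\frac{Aj}j=3v-\frac12,\qquad \ell_2:=\frac{A^2j}j=\ell^2-6v(1-v).$$
Hence
$$\frac{9\tau'}j=9-(1-w)\ell_2+w\ell\ge9-\frac{25}4-\frac12>0,$$
and
$$\frac{9w(\tau'+a_1')}j=(1-w)\big[(3-w)\ell_2+12\ell+9\big]-w(3-w)\ell .$$
The square bracket is at least $-18v+36v+3\ge3$. Since $wv\le\frac1{10}$, we also have $-w(3-w)\ell\ge w-\frac9{10}$. So the right-hand side is at least $3(1-w)+w-\frac9{10}\ge\frac1{10}$. ∎

Fix such a function $j$. Note that $j(0)>0$.

### 5.2. Exact solutions with variable viscosity

For invariant functions $\varphi,\chi$ on $S^5$ and $b\in\mathbb R$, let
$$u=\varphi\,\mathbf x+r\nabla_S\chi+b(\log r)\,\mathbf x .$$
Then $\varepsilon u-b(\log r)\mathrm{Id}$ is $0$-homogeneous. Its radial, mixed and tangential blocks are
$$\varphi+b,\qquad\tfrac12\nabla_S\varphi,\qquad\varphi\,\mathrm{Id}+\nabla_S^2\chi,$$
and its trace is $d=6\varphi+\Delta_S\chi+b$. In particular, $\varepsilon^Du$ is $0$-homogeneous.

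Let $a$ be invariant and $0$-homogeneous. The radial component of $r\operatorname{div}(a\,\varepsilon^Du)$ is
$$\tfrac12\operatorname{div}_S(a\nabla_S\varphi)+a(6\varphi+6b-d).$$
Its tangential component $\mathcal T$ is an invariant vector field on $S^5$. It is therefore parallel to $\nabla_S\xi$ and is a gradient. Write $\mathcal T=\nabla_S\pi_0$, where $\pi_0=\Delta_S^{-1}\operatorname{div}_S\mathcal T$ has mean zero.

Given small parameters $\lambda$ and $\kappa$, put
$$a=1+\lambda a_1+\vartheta\xi^2,\qquad b=-\kappa c/12 .$$
We solve the following equations for $(\varphi,\chi,c,\vartheta)$, with $c,\vartheta\in\mathbb R$:
$$\operatorname{div}_S(a\nabla_S\varphi)+2a(6\varphi+6b-d)=c,\qquad d+\kappa\pi_0=0.\tag{5.4}$$
With $\pi=\frac c2\log r+\pi_0$, these equations give
$$\operatorname{div}(a\,\varepsilon^Du)=\nabla\pi,\qquad \operatorname{div}u=-\kappa\pi\qquad\text{in }\mathbb R^6\setminus\{0\}.\tag{5.5}$$

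We take invariant $\varphi,\chi\in C^{4,1/2}(S^5)$ with $\int(\varphi-\xi)\xi=0$ and $\int\chi=0$. Then (5.4) defines a smooth map into pairs of invariant $C^{2,1/2}$ functions. At $\lambda=\kappa=0$ it has the solution $(\xi,\xi/2,0,0)$, which is $u=\mathsf N\mathbf x$. The linearization in the unknowns is
$$(\varphi,\chi,c,\vartheta)\mapsto\big((\Delta_S+12)\varphi-2d-c+8\vartheta\,\xi w,\ \ d\big),\qquad d=6\varphi+\Delta_S\chi .$$

This is an isomorphism. The second component determines the mean of $\varphi$. On invariant functions, the kernel of $\Delta_S+12$ is spanned by $\xi$, and $\int\xi^2w>0$. So the first component determines $c$, $\vartheta$ and $\varphi$. The second component then determines $\chi$.

By the implicit function theorem, (5.4) has a solution depending smoothly on small $(\lambda,\kappa)$. For $\kappa\ge0$, (5.5) is a linear Stokes or Lamé system with smooth coefficients, so $u$ is smooth away from the origin. Since $a\,\varepsilon^Du$ is bounded and $\pi=O(1+|\log r|)$, (5.5) holds weakly in all of $\mathbb R^6$.

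Let $\kappa=0$, and let $\chi_1$ have mean zero with $\chi_1'=Q/2$. By (5.1), $6\varphi_1+\Delta_S\chi_1=0$. The function $\varphi_1$ is even, hence orthogonal to $\xi$. By (5.2), the $\lambda$-derivative of the solution at $\lambda=0$ is therefore
$$(\varphi_1,\ \chi_1,\ -20j(0),\ 0).$$
The corresponding vector field is $u_1=Q\,\mathsf N\mathbf x-\frac13wQ'\,\mathbf x$. Using $\mathbf x\cdot\nabla\xi=0$ and $\mathsf N\mathbf x\cdot\nabla\xi=2w$, we find $\mathsf N:\nabla u_1=6\tau$. Thus $t=|\varepsilon^Du|$ satisfies, in $C^2(S^5)$,
$$t=\sqrt6\,\big(1+\lambda\tau+O(\lambda^2)\big),\qquad at=\sqrt6\,\big(1+\lambda(\tau+a_1)+O(\lambda^2)\big).$$
By Lemma 7 and (5.1), for small $\lambda>0$,
$$t'>0\ \text{ and }\ (at)'>0\ \text{ on }[-1,1],\qquad c\ne0 .\tag{5.6}$$
For fixed $\lambda$, (5.6) persists for all small $\kappa>0$.

### 5.3. The constitutive law

Choose $t_*\in\mathcal I$ and put $a_*=g_0'(t_*)/t_*$. Multiply $u$ by $t_*/\sqrt6$, multiply $a$ by $a_*$, and multiply $\pi$ by the product of these factors. Then (5.5) holds with $\kappa/a_*$ in place of $\kappa$.

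By (5.6), the curve $\xi\mapsto(t,at)$ is the graph of a smooth function with positive derivative on a compact interval. For small $\lambda$ and $\kappa$, this curve is as close as we like to the point $(t_*,g_0'(t_*))$. We can therefore extend it to a smooth positive function $g'$ with $g''>0$ that equals $g_0'$ outside $\mathcal I$. By construction, $a=g'(t)/t$.

For $\kappa=0$, the map $u$ is $1$-homogeneous, Lipschitz and divergence free, and (5.5) is the system in (a). The function $|\varepsilon u|=t$ is $0$-homogeneous and nonconstant, so it is discontinuous at the origin. For $n>6$, use the field $(u(\mathbf x),0)$ on $\mathbb R^6\times\mathbb R^{n-6}$.

For large $K$, take $\kappa=a_*/K$. Then (5.5) is the Euler–Lagrange system of the convex functional in (b), so $u$ is a local minimizer. Again $|\varepsilon^Du|$ is discontinuous at the origin. Since $c\ne0$, the function $\operatorname{div}u=-\pi/K$ diverges logarithmically there. ∎

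## References

[BC] H. Beirão da Veiga, F. Crispo, *On the global regularity for nonlinear systems of the p-Laplacian type*, arXiv:1008.3262.

[BD] L. Behn, L. Diening, *Global regularity for nonlinear systems with symmetric gradients*, arXiv:2310.17310.

[CGPS] A. Cianchi, F. Giannetti, A. Passarelli di Napoli, C. Scheven, *Fractional higher differentiability of solutions to strongly nonlinear Stokes systems*, arXiv:2511.22675.

[DK] L. Diening, P. Kaplický, *$L^q$ theory for a generalized Stokes system*, Manuscripta Math. 141 (2013).

[DKS] L. Diening, P. Kaplický, S. Schwarzacher, *Campanato estimates for the generalized Stokes system*, arXiv:1211.3893.

[DSV] L. Diening, B. Stroffolini, A. Verde, *Everywhere regularity of functionals with $\varphi$-growth*, Manuscripta Math. 129 (2009).

[FS] M. Fuchs, G. Seregin, *Variational methods for problems from plasticity theory and for generalized Newtonian fluids*, Lecture Notes in Math. 1749, Springer, 2000.

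[G] F. Gmeineder, *Partial regularity for symmetric-convex functionals of linear growth*, arXiv:1610.08943.

[KMS] P. Kaplický, J. Málek, J. Stará, *$C^{1,\alpha}$-solutions to a class of nonlinear fluids in two dimensions: stationary Dirichlet problem*, Zap. Nauchn. Sem. POMI 259 (1999).

[MS] C. Mooney, O. Savin, *Some singular minimizers in low dimensions in the calculus of variations*, Arch. Ration. Mech. Anal. 221 (2016).

[N] J. Nečas, *Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity*, in Theory of Nonlinear Operators, Akademie-Verlag, 1977.

[O] J. Ok, *Regularity of elliptic systems with Uhlenbeck structure*, arXiv:2611.08635.

[SY] V. Šverák, X. Yan, *Non-Lipschitz minimizers of smooth uniformly convex functionals*, Proc. Natl. Acad. Sci. USA 99 (2002).

[U] K. Uhlenbeck, *Regularity for a class of non-linear elliptic systems*, Acta Math. 138 (1977).
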